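\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\gm}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Rep}{Rep}
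\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{The stable center conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split connected reductive group over a local field $F$ of positive
characteristic. We show that the stable distributions in the Bernstein center of $G(F)$
form a unital subalgebra, as conjectured by Bezrukavnikov, Kazhdan and Varshavsky. There is
no restriction on the characteristic or on the depth. We describe this subalgebra in terms of
a partition of the discrete series into finite stable packets.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\noindent{\bf The stable center conjecture.}
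Fix $F=\B{F}_q((t))$, of characteristic $p$, and a split connected reductive group $G$ over $F$.
An element $z$ of the Bernstein center $Z_G$ acts on $C_c^\infty(G(F))$. It is determined by
the invariant distribution $\nu_z$ whose value on $g\mapsto f(g^{-1})$ is $(zf)(1)$.
A function $f$ is {\em unstable} if its strongly regular stable orbital integrals vanish, and
a distribution is {\em stable} if it kills all unstable functions. Let $Z_G^{st}$ be the space
of those $z$ for which $\nu_z$ is stable.

Bezrukavnikov, Kazhdan and Varshavsky conjectured that $Z_G^{st}$ is a unital subalgebra of $Z_G$
\cite[3.1.4(a)]{BKV1}. Their main theorem concerns one element, the depth zero projector $z^0$.
It says that the restriction of $\nu_{z^0}$ to the regular semisimple locus is stable, when $G$ is
semisimple and simply connected and $p$ exceeds twice the Coxeter number.

\vskip 8pt\noindent{\bf Main results.}
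We prove the conjecture for every $p$ and in every depth. Write $d(\pi)$ for the formal degree
and $i_M$ for normalized parabolic induction from a Levi subgroup $M$.

\begin{Main}\label{T:A}
The discrete series of each split group $G(F)$ has a partition into finite sets $\Sigma$, called packets,
with the following properties.

(a) The virtual character $\Th_\Sigma=\sum_{\pi\in\Sigma}d(\pi)\pi$ is stable. Every stable linear
combination of discrete series characters is a combination of the $\Th_\Sigma$.

(b) A function $f$ is unstable if and only if $i_M(\Th_\Sigma)(f)=0$ for every Levi subgroup $M\subset G$
and every packet $\Sigma$ of $M$.
\end{Main}

\begin{Main}\label{T:B}
For $z\in Z_G$ the following conditions are equivalent.

(i) The distribution $\nu_z$ is stable.

(ii) The operator $z$ preserves the space of unstable functions.

(iii) For every $M$ and every packet $\Sigma$ of $M$, the scalar by which $z$ acts on $i_M(\pi)$ is
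the same for all $\pi\in\Sigma$.

In particular, $Z_G^{st}$ is a unital subalgebra of $Z_G$. It contains the image of the spectral
Bernstein center of Fargues--Scholze.
\end{Main}

The depth zero form \cite[3.1.11(a)]{BKV1} of the conjecture follows (Corollary \ref{C:zero}).
We do not prove the second part \cite[3.1.4(b)]{BKV1}, which identifies the characters of $Z_G^{st}$ with
semisimple Langlands parameters. As in \cite[\S3]{BKV1}, we consider only split groups.

\vskip 8pt\noindent{\bf Our approach.}
Averaging over elliptic stable classes is an orthogonal projector on the span of the discrete series.
We show that, up to a change of signs of the basis vectors, its matrix is non-negative.
The packets then come from the Perron--Frobenius theorem.

The projector is a limit of normalized Hecke operators on $\Bun_G$. We construct a quotient of a
category of sheaves on $\Bun_G$ which is generated by the discrete series, and on which the Hecke operators
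act through the representations of a finite group. This forces the required signs.

Automorphic forms with Zariski dense Galois parameter are used three times. They show that the discrete series
survive in the quotient, that the group just mentioned is finite, and that stability on the elliptic
set implies stability everywhere.

\vskip 8pt\noindent{\bf Plan of the paper.}
Section 1 contains the harmonic analysis that we need in characteristic $p$. Section 2 deals with Hecke operators
and Section 3 with automorphic forms. We construct the packets in Section 4 and prove Theorems \ref{T:A}
and \ref{T:B} in Section 5.

\vskip 8pt\noindent{\bf Conventions.}
We fix a prime $\ell\ne p$ and identify $\La:=\ov{\B{Q}}_\ell$ with $\B{C}$. Discrete series have unitary central
character. Tori are a trivial case of everything below. The Lefschetz formula of \cite{HKW} is stated there in
characteristic zero. In \ref{P:HKW} we go through its proof in our setting.

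\vskip 8pt\noindent{\bf Related works.}
The depth $r$ projectors are stable for very good $p$ by \cite{BKV2}. Further elements of the center are
studied in \cite{Ch,BL}. In characteristic zero, Varma \cite{Va} introduced condition (ii) and deduced its
equivalence with (i) from the conjectural existence of tempered $L$-packets; our last step follows his idea. Also in
characteristic zero, Hansen \cite{Han} proved (ii) for the image of the spectral center. The equivalence of (i) and (ii)
is recorded as a conjecture in \cite{BK}.

The description of stable averaging by Hecke operators is due to Fu \cite{Fu}; see also \cite{KV}.
The passage from elliptic stability to stability by a global argument goes back to Arthur \cite{Ar}.
Global purity was applied to local parameters in \cite{GHS}, and our patching argument is modeled on \cite{BHKT}.
The decomposition in Section 4 is an analog of the windows of \cite{HL}. Local integrability of characters in
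characteristic $p$ is available under various restrictions \cite{Ts,AAGKS}. We prove a weaker statement which holds
in general and suffices here.

\section{Harmonic analysis in positive characteristic}

\subsection{Characters near the singular locus}

\begin{Emp}\label{E:not}{\bf Notation.}
(a) Let $G^{sr}\subset G(F)$ be the strongly regular semisimple locus. Characters are locally constant on it.
We write $O_\gm$ and $SO_\gm$ for orbital and stable orbital integrals. A function on $G^{sr}$ is {\em stable}
if it is constant on stable classes. Let $\Xi=\Xi_G$ be the discrete group of elements $\mu(t)$, where $\mu$ runs over
the central cocharacters of $G$. Then $G(F)/\Xi$ has compact center.

(b) We consider formal sums $J=\sum a_\pi\pi$ of irreducible representations which are {\em locally finite}, that is, which have
finitely many terms in each Bernstein component. Such a sum defines a distribution $f\mapsto\sum a_\pi\Tr\pi(f)$.

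(c) Let $P=MN$ be a parabolic subgroup and $r_P$ the normalized Jacquet functor. Let $M^+\subset M(F)$ consist of the
elements whose eigenvalues on $\Lie N$ have absolute value less than $1$. The conjugation map $G(F)\times M^+\to G(F)$ is
submersive. Pushing forward $f'\in C_c^\infty(M^+)$ gives $f\in C_c^\infty(G(F))$ such that
$\int_Gfh=\int_M f'\delta_P^{-1/2}h$ for all bounded class functions $h$. Casselman's theorem \cite{Ca} says that
\begin{equation}\label{Eq:cas}
\Tr\pi(f)=\Tr r_P\pi(f').
\end{equation}
Every element which is not compact modulo the center is conjugate into $M^+$ for a proper $P$ \cite{De1}.
\end{Emp}

\begin{Prop}\label{P:sing}
Let $D\neq0$ be a conjugation invariant regular function on $G$, let $\pi$ have finite length, and let
$f\in C_c^\infty(G(F))$. Then $\Tr\pi(f\cdot1_{|D|\le q^{-n}})\to0$ as $n\to\infty$.
\end{Prop}

\begin{proof}
We may assume that $f$ is supported near an element $g$. If $g$ is not compact modulo the center, we conclude by
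\eqref{Eq:cas} and induction on the rank, since $D|_M\ne0$. Otherwise $g$ fixes a point $x$ of the building.
We may assume that $f$ is supported on $gG_x$, where $G_x$ is the parahoric subgroup, and that $(\pi,V)$ is irreducible,
trivial on $\Xi$, and of depth at most an integer $e$.

Since $D$ is Lipschitz on $gG_x$, the function $f_n=f\cdot1_{|D|\le q^{-n}}$ is bi-invariant under $G_{x,m}$ with $m=n+O(1)$.
By the stabilization result of \cite[\S4]{BKV2}, there is a finite convex $\Stab(x)$-stable subcomplex $Y$, of radius
$O(n)$ around $x$, such that $V^{G_{x,m}}\subset\sum_{s\in Y}V^{G_{s,e+}}$. For such a $Y$, \cite[Prop. 4.1]{MS} gives
\[
\Tr\pi(f_n)=\sum_{s\in Y}\int_{\Stab(s)}\pm f_n(y)\Tr(y,V^{G_{s,e+}})\,dy .
\]
The integrands are bounded uniformly in $s$ and $n$. There are $O(n^{\rk G})$ orbits of $G_x$ on $Y$.
The set $\{y\in gG_x: ys=s\}$ is empty or a coset of $G_x\cap\Stab(s)$. So the contribution of the orbit of $s$ is at most
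a constant times the proportion of this coset on which $|D|\le q^{-n}$.

Choose $s$ in a fixed apartment through $x$. Then $s$ is fixed by a compact open subgroup $B_0$ of $B(F)$, where $(B,B_0)$ belongs to a finite
list indexed by the Weyl chambers. For every $y$, the function $b\mapsto D(yb)$ on $B$ is non-zero. Indeed, the $B$-conjugates of $yB$ fill
a Bruhat cell, whose closure contains $B$. As $y$ runs over the compact set $gG_x$, these functions are polynomials of bounded degree whose
norms are bounded below. The usual sublevel estimate for polynomials shows that $|D(yb)|\le q^{-n}$ on a proportion $O(q^{-\delta n})$ of $B_0$,
with $\delta>0$ independent of $y$. Hence $\Tr\pi(f_n)=O(n^{\rk G}q^{-\delta n})$.
\end{proof}

Take $D$ vanishing outside $G^{sr}$. Since $|D|$ is a stable function, the Weyl integration formula gives the following.

\begin{Cor}\label{C:sing}
A finite virtual character is a stable distribution if and only if its restriction to $G^{sr}$ is a stable function.
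\end{Cor}

\subsection{Stability of the unit}

\begin{Prop}\label{P:unit}
If $f$ is unstable, then $f(1)=0$.
\end{Prop}

\begin{proof}
For an integer $n\ge1$ put $G_n=\bigcup_xG_{x,n}$. This set is open and closed \cite[\S3.7]{AD}, and its characteristic function is stable.
Indeed, stably conjugate elements of $G^{sr}$ are conjugate over $F^{nr}$, because $H^1(F^{nr},T)=0$ for every torus $T$. Moreover, for $\gm\in G(F)$ the set of $x$
with $\gm\in G(F^{nr})_{x,n}$ is convex and Galois stable, so it has a Galois fixed point if it is non-empty.

Thus $\int_{G_n}f=0$ for all $n\geq 1$. We show that these equations alone imply $f(1)=0$. Let $I$ be the Iwahori subgroup of an alcove $C_0$, and
put $I_n=G_{C_0,n}$. Restricting $f$ to $G_1$, conjugating its pieces into $I$ and averaging, we may assume that $f$ is supported on $I$ and invariant
under conjugation by $I$. The equations are $\B{Q}$-linear, so we may also assume that $f$ takes values in $\B{Z}$.

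For each $\gm$, the facets $s$ with $\gm\in G_{s,n}$ form a closed convex subcomplex. Hence on $I$ we have
$1_{G_n}=\sum_{s\in Y}(-1)^{\dim s}1_{G_{s,n}}$ for every large finite convex $I$-stable subcomplex $Y$. Each $I$-orbit of facets contains one facet of a fixed
apartment $\C{A}\supset C_0$. Counting affine roots $a$, we get
\[
\vol(I_n)^{-1}\int_{G_n}f=\sum_{s\in Y\cap\C{A}}(-1)^{\dim s}q^{m(s,n)}f_{s,n},
\]
where $m(s,n)=\#\{a: 0<a<n\text{ on }C_0,\ a\le0\text{ on }s\}$ and $f_{s,n}$ is the average of $f$ over $G_{s,n}\cap I$.

The numbers $f_{s,n}$ have bounded denominators, and $m(s,n)$ is large when both $n$ and the distance from $s$ to $C_0$ are large.
Fix $s$ and let $n$ be large. Then $f_{s,n}=f(1)$, and $m(s,n)$ is the length of the alcove farthest from $C_0$ whose closure contains $s$.
So the right hand side converges {\em $p$-adically} to
\[
f(1)\sum_Cq^{l(C)}\sum_{s}(-1)^{\dim s},
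\]
where $C$ runs over the alcoves of $\C{A}$ and $s$ over the facets whose farthest alcove is $C$. These facets correspond to the subsets of the set of walls
of $C$ which separate it from $C_0$. The inner sum therefore vanishes unless $C=C_0$, and the limit is $\pm f(1)$.
\end{proof}

\subsection{Tempered and elliptic virtual characters}

\begin{Lem}\label{L:jac}
Induction preserves the stability of locally finite sums. If $J$ is stable, then so is the component of $r_P(J)$ belonging to any
character of the connected center of $M$.
\end{Lem}

\begin{proof}
The first assertion holds because constant terms of unstable functions are unstable. For the second, let $f'$ be unstable on $M$.
For central and sufficiently contracting $a$, the translate $af'$ is supported on $M^+$. The function attached to it in \ref{E:not}(c) is
orthogonal to all bounded stable functions, so it is unstable. By \eqref{Eq:cas} we get $r_P(J)(af')=0$. This is a finite combination of characters of $a$,
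so each of its components vanishes.
\end{proof}

\begin{Emp}\label{E:A}{\bf The operator $A$.}
For tempered $J$, let $r^w_M(J)$ be the weak constant term, that is, the part of $r_P(J)$ with unitary central characters.
It is tempered and satisfies the geometric lemma \cite[III.3]{Wa}. The formal argument of \cite[5.5]{BDK} then gives constants $c_M$ such that
\[
A=\mathrm{Id}+\sum_{M\ne G}c_M\,i_Mr_M^w
\]
kills every properly induced tempered representation. The operator $A$ fixes the discrete series. By Lemma \ref{L:jac} it preserves stability.
\end{Emp}

\begin{Emp}\label{E:ell}{\bf The elliptic pairing.}
(a) Let $\ov{R}$ be the complexified Grothendieck group of finite length representations of $G(F)/\Xi$, modulo the properly induced ones.
It is spanned by tempered representations. The Euler--Poincar\'e form $\lan\cdot,\cdot\ran$, taken antilinear in the first variable, is positive definite on
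$\ov{R}$. On tempered virtual representations its radical is spanned by the properly induced tempered ones. For a discrete series $\pi$ and an irreducible tempered
$\pi'$ of $G(F)/\Xi$, all groups $\Ext^j(\pi,\pi')$ vanish except for $\End(\pi)$. These facts hold in every characteristic \cite{OS}.

(b) For $\Th\in\ov{R}$ there is an Euler--Poincar\'e function $f_\Th$ on $G(F)/\Xi$ with $\Tr\pi(f_\Th)=\lan\Th,\pi\ran$ for all $\pi$. For elliptic $\gm\in G^{sr}$ one has
$O_\gm(f_\Th)=\ov{\Th(\gm)}$ \cite[III.4]{SS}. The other strongly regular orbital integrals vanish, by descent and the density theorem of \cite{Ka}. For a discrete series $\pi$,
the Plancherel formula gives $f_\pi(1)=d(\pi)$.

(c) By (b) and Proposition \ref{P:sing}, $\lan\Th,\Th'\ran$ is the integral of $\ov{\Th}\Th'$ over the elliptic classes. So $\ov{R}$ embeds isometrically in the $L^2$-space of these classes.
Let $\Th\mapsto\Th^{st}$ be the orthogonal projector on this space given by averaging over stable classes. Then $f_\Th$ is unstable if and only if $\Th^{st}=0$.
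\end{Emp}

\section{Hecke operators}

\subsection{Sheaves on $\Bun_G$}

\begin{Emp}\label{E:par}{\bf Parameters.}
(a) Put $H=\wh{G}/Z(\wh{G})$. Let $\Par_G$ and $\Par_H$ be the stacks of Langlands parameters with values in $\wh{G}$ and $H$, and put $Z_G^{spec}=\C{O}(\Par_G)$.
Fargues and Scholze \cite{FS} construct a map $Z_G^{spec}\to Z_G$, and hence semisimple parameters $\vp_\pi$. These are compatible with parabolic induction, twisting
and central characters. They are independent of $\ell$ \cite{Sch}.

(b) We call a semisimple parameter $\vp$ {\em of tempered type} if its projection to $H$ extends to a Weil--Deligne parameter $\psi=(\vp,N)$ which is pure of weight zero.
Then $\psi$ is unique up to conjugacy. The hyperbolic part of $\vp(\Fr)$ is $h(q^{-1/2})$, where $h$ is a Jacobson--Morozov cocharacter of $N$. We say that $\vp$ is
{\em of discrete type} if moreover the centralizer $S_\psi\subset H$ is finite.

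(c) Any extension $(\vp,N')$ whose centralizer in $H$ contains no non-trivial torus is pure, so that $\vp$ is of discrete type. In that case $H^1(W_F,\operatorname{ad}\psi)=0$,
so the point $\psi$ is an open substack $BS_\psi\subset\Par_H$.
\end{Emp}

\begin{Emp}\label{E:bun}{\bf Notation.}
(a) Let $D(\Bun_G)$ be the category of $\La$-sheaves of \cite{FS}, with the six functor formalism used in \cite{HHS}. For $b\in B(G)$ we have functors $i_b^*$ and $i_{b!}$, and the left
adjoint $i_{b\sharp}$ of $i_b^*$. We write $i$ for the open embedding $i_1$. An object is {\em finite} if it is compact and ULA, that is, if it has finitely many non-zero stalks, all of finite length.

(b) For $V\in\Rep\wh{G}$, the Hecke operator $T_V$ carries an action of $W_F$, preserves finite objects, and is biadjoint to $T_{V^*}$. These operators extend to the spectral action of
$\Perf(\Par_G)$ \cite[IX, X]{FS}. We say that a finite object {\em has parameter $\vp$} if it is killed by a power of the maximal ideal $\mathfrak{m}_\vp\subset Z_G^{spec}$.

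(c) We use the normalized functors $\Eis_P=\Eis_{P!}$ of \cite{HHS}. They preserve compact objects and, on each component of $\Bun_M$, ULA objects over any coefficient ring.
On the trivial stratum of $\Bun_M$, the functor $\Eis_P$ is $i_!$ composed with normalized induction.

Let $b$ be non-basic, and let $M$ be the centralizer of its Newton point. Then $b$ comes from a basic element of $B(M)$, with the same group $G_b$. There are opposite parabolics $P_b$ and $P_b^-$ with Levi $M$ such that,
on the corresponding stratum, $\Eis_{P_b}$ and $\Eis_{P_b^-}$ are $i_{b!}$ and $i_{b\sharp}$, up to a common shift and twist \cite[\S2]{HHS}.
We absorb this shift and twist into $i_{b!}$, $i_{b\sharp}$ and $i_b^*$. Then these functors preserve parameters \cite[IX.7.2]{FS}.
\end{Emp}

For Borel subgroups the next lemma is \cite[Thm. 6.1]{Ham}. The general case is announced in \cite{HHS}.

\begin{Lem}\label{L:fil}
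Let $V=\bigoplus V_\xi$ be the decomposition of $V\in\Rep\wh{G}$ under $Z(\wh{M})$, and let $\om\in X^*(M)_{\B{R}}$ be strictly $P$-dominant.
Then $T_V\Eis_P(X)$ has a finite $W_F$-equivariant filtration, indexed by the numbers $j=\lan\xi,\om\ran$, with graded pieces
$\bigoplus_{\lan\xi,\om\ran=j}\Eis_P(T_{V_\xi}X)$. Its direction depends only on the sign conventions.
\end{Lem}

\begin{proof}
By base change, $T_V\Eis_P(X)$ is a pushforward with compact supports from $\Bun_P\times_{\Bun_G}\Hck_G$. The semi-infinite orbits stratify this stack by
the components $\Hck_P^\xi$ of the Hecke stack of $P$. A stratum specializes only to strata whose values $\lan\xi,\om\ran$ lie strictly on one fixed side of its own
\cite[VI.3]{FS}. Excision gives a filtration over $\operatorname{Div}^1$.

On a stratum, we first push forward along $\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P$, where $\Bun_P$ records the modified bundle. The fibers of this map are those of
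$\operatorname{Gr}_P\to\operatorname{Gr}_M$. By the projection formula, the Satake sheaf of $V$ is replaced by its constant term. This is the Satake sheaf of $V_\xi$, up to a shift
and a Tate twist proportional to $\lan\xi,\rho_P\ran$ \cite[VI.7, VI.11]{FS}. The normalizing factor in $\Eis_P$ cancels the shift and the twist. For the twist, this is also forced by the
compatibility of parameters with normalized induction.
\end{proof}

\subsection{Hecke operators and stable averaging}

Let $\gm\in G^{sr}$ be elliptic with centralizer $T$, and let $T_{sc}$ be the preimage of $T$ in $G_{sc}$. The conjugacy classes in the stable class of $\gm$ are indexed by the image
of $X_*(T_{sc})$ in $H^1(F,T)$. Write $\gm_\mu$ for the class given by $\mu\in X_*(T_{sc})$.

\begin{Prop}\label{P:HKW}
Let $V\in\Rep H$ and let $\pi$ have finite length. The character of $i^*T_Vi_!\pi$ at $\gm$ equals $\sum_\mu\dim V_\mu\cdot\pi(\gm_\mu)$, where $\pi(\cdot)$ denotes the character of $\pi$.
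\end{Prop}

\begin{proof}
In characteristic zero this is \cite[Thm. 6.5.2]{HKW}. The proof has four steps, and each applies to $F$.

(1) The Lefschetz--Verdier formalism of \cite[\S4]{HKW} concerns v-stacks over $\ov{\B{F}}_p$ and does not involve $F$. It attaches to a ULA complex $X$ with torsion coefficients a class on the inertia
stack of $\Bun_G$. On the trivial stratum this class is the trace distribution of $i^*X$. The class is compatible with proper pushforward and exterior products. So, as in \cite[\S6]{HKW},
the trace distribution of $i^*T_VX$ near $\gm$ is a sum over the fixed points of $\gm$ in the affine Grassmannian. Each term is the local term of the Satake sheaf times the class of $X$ at the modified bundle.

(2) Since $\gm$ is strongly regular, the relevant fixed points are the $\mu\in X_*(T_{sc})$. The modification of the trivial bundle at $\mu$ is induced from a $T$-bundle. As $T$ is elliptic, it is semistable of degree zero,
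hence trivial, and $\gm$ acts on it as $\gm_\mu$. This uses only the description of $T$-bundles and of basic bundles, which \cite{FS} gives in both characteristics.

(3) The local term at $\mu$ is $\dim V_\mu$. In \cite[\S5]{HKW} this is reduced to the same statement for an algebraic affine Grassmannian, by a degeneration from the $B_{dR}$-Grassmannian. For our $F$ the
$B_{dR}$-Grassmannian is already the analytification of the algebraic one.

(4) This proves the formula for $\pi$ with an invariant lattice. It extends to all $\pi$ by varying unramified characters of Levi subgroups, as in \cite[\S6.5]{HKW}. Here characters are used only on $G^{sr}$.
\end{proof}

\begin{Cor}\label{C:avg}
Put $V_0=1\oplus\Lie H$, and let $\C{T}$ be the operator $(\dim V_0)^{-1}i^*T_{V_0}i_!$ on $\ov{R}$. Then $\Th^{st}=\lim_n\C{T}^n\Th$, and $\Th\mapsto\Th^{st}$ is a polynomial in $\C{T}$.
In particular, it preserves $\ov{R}$ and the parameters. Moreover, $\C{T}^n$ is a positive multiple of $i^*T_{V_0^{\otimes n}}i_!$.
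\end{Cor}

\begin{proof}
On each stable class, $\C{T}$ is convolution with a symmetric probability measure on a finite abelian group. The support of this measure contains $0$ and generates the group.
Only finitely many such measures occur, because each is determined by a subgroup of the Weyl group. The last assertion follows from the formula in Proposition \ref{P:HKW}.
\end{proof}

\subsection{Negligible objects}

\begin{Emp}\label{E:neg}{\bf Definition.}
A section $a$ of the vector bundle $V\in\Rep H$ on $\Par_H$ gives maps $a_X:X\to T_VX$. For a point $\psi$ of $\Par_H$, we call a finite object $X$ {\em $\psi$-negligible} if $a_X=0$ for some $V$ and some $a$
with $a(\psi)\ne0$.

Taking tensor products of sections, we see that the negligible objects form a thick subcategory, stable under $\Perf(\Par_H)$. It contains $K\ast X$ whenever $K\in\Perf(\Par_H)$ is acyclic at $\psi$.
Indeed, choose $a$ vanishing on the support of $K$ but not at $\psi$. Then $a^{\otimes n}\otimes K=0$ for large $n$, by tensor nilpotence \cite[\S3]{Th} on the affine scheme of cocycles.
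\end{Emp}

Fix a positive semidefinite Weyl invariant rational form $(\cdot,\cdot)$ on the real weight space of $G$, with kernel $X^*(G)_{\B{R}}$.

\begin{Prop}\label{P:neg}
There is a sign $\epsilon$, depending only on conventions, with the following property. Let $P=MN$ be proper and let $\om$ be strictly $P$-dominant. Let $X$ be a finite object on $\Bun_M$ with parameter $\vp_M$,
and let $\la\in X^*(M)_{\B{R}}$ be the real part of its central character. Assume that $\vp_M$ induces a parameter $\vp$ of tempered type for $G$, with pure extension $\psi$. Then $\Eis_P(X)$ is $\psi$-negligible in each of the following cases:

(a) $\epsilon(\la,\om)>0$;

(b) $(\la,\om)=0$ and $\vp$ is of discrete type.
\end{Prop}

\begin{proof}
Choose $h$ as in \ref{E:par}(b) in a maximal torus of the image of $\wh{M}$. By compatibility with central characters, $(h,\om)=\pm2(\la,\om)$ with a universal sign.
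The form turns $h$ into a rational weight $h^\flat$ of $H$. Let $V$ be the irreducible representation with extremal weight $kh^\flat$, for a sufficiently divisible $k>0$.
Since $h$ is conjugate to $-h$, the lowest and the highest eigenspaces of $h$ on $V$ are the lines $V^\mp$ of weights $\mp kh^\flat$.

Choose $\iota\in I_F$ with $\vp(\iota)=1$ and with non-trivial image in $\B{Z}_\ell(1)$. By the Cayley--Hamilton theorem, a power of the characteristic polynomial of $\vp_M(\Fr)$ on $V_\xi$ kills $T_{V_\xi}X$.
So there are polynomials $e^\pm$ in $\Fr$ which act as the projectors onto the generalized eigenspaces given by $V^\pm$. We choose them to do so on the filtered object of Lemma \ref{L:fil}, and on $V$ at all points over $\vp$. Put
$a=e^+\iota e^-\in\La[W_F]$. It defines a section of $\End V$. By the theory of $\mathfrak{sl}_2$, a power of $N$ maps $V^-$ onto $V^+$, so $a(\psi)\neq0$. It suffices to show that $a$ kills $T_V\Eis_P(X)$, possibly after replacing $V$ by a tensor power.

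The images of $e^\pm$ are concentrated in the filtration degrees $\pm k(h,\om)$, and $a$ is a filtered map from one image to the other. For one of the two signs of $(h,\om)$, such a map must vanish. This defines $\epsilon$ and proves (a).

In case (b) both images lie in degree $0$, so $a$ is obtained by applying $\Eis_P$ to the action of $a$ on $T_{V|_{\wh{M}}}X$. We claim that $a$ vanishes at every point of $\Par_M$ over $\vp_M$.
Let $N'$ be the monodromy at such a point. Choose a Jacobson--Morozov cocharacter $h'$ of $N'$ commuting with $\vp$. Then $h''=h-h'$ commutes with $N'$ and is orthogonal to $h'$, so it acts on $V^\pm$ by $\pm k(h'',h'')$.
If $a\neq0$ at our point, a power of $N'$ maps $V^-$ onto $V^+$, so $h''=0$. Then $(\vp,N')$ is pure and factors through a proper Levi subgroup. This contradicts the finiteness of $S_\psi$.

By the Nullstellensatz, $a^{\otimes n}$ is divisible by any given power of $\mathfrak{m}_{\vp_M}$ once $n$ is large. It then kills $T_{V^{\otimes n}|_{\wh{M}}}X$. The extreme lines of $V^{\otimes n}$ are $(V^\pm)^{\otimes n}$, so the operator $a$
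formed for $V^{\otimes n}$ acts there as $a^{\otimes n}$. This proves (b).
\end{proof}

We will see in Corollary \ref{C:temp} that $\epsilon=1$.

\section{Automorphic forms with dense parameter}

\subsection{A supply of stable virtual characters}

\begin{Emp}\label{E:glob}{\bf Notation.}
(a) Let $K=\B{F}_q(t)$, with Galois group $\Gamma$ and adeles $\B{A}$. Let $v$ be the place with $K_v=F$. Let $\C{C}$ be the space of cusp forms on $G(K)\Xi\backslash G(\B{A})$.

(b) V.~Lafforgue \cite{LaV} attaches excursion operators on $\C{C}$ to invariant functions on the groups $H^n$. Their eigensystems are semisimple homomorphisms $\sigma:\Gamma\to H(\La)$. Let $S$ be a finite set of places. The excursion
algebra contains the spherical Hecke operators outside $S$ which come from $\Rep H$. For an eigensystem $c$ of these Hecke operators, let $\C{C}_c$ be the eigenspace. We call $c$ {\em dense} if some $\sigma$ occurring in $\C{C}_c$ has Zariski dense image.
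Then no other $\sigma$ occurs \cite[Prop. 6.4]{BHKT}.

(c) Fix a level $U^v$ away from $v$. By \cite[Thm. E]{LH}, after taking $\Xi$-coinvariants, there is an object $\C{I}\in D(\Bun_G)$ with the following property. For $V\in\Rep H^I$, the cohomology of $i^*T_V\C{I}$ is the compactly supported cohomology of the
stack of shtukas, with level $U^v$ and infinite level at $v$. The identification is $W_F^I$-equivariant and natural in $(I,V)$. On this cohomology the action of $W_F^I$ extends to the global Weil group \cite{Xue}.
In particular, $i^*\C{I}=C_c^\infty(G(K)\Xi\backslash G(\B{A})/U^v)$, and local excursion operators act on $\C{C}$ as the corresponding global ones. The last statement holds at every place.

(d) For a test function $f^v$ on the group $\prod_{x\in S\smallsetminus v}G(K_x)$, let $J_c$ be the locally finite sum given by $J_c(f)=\Tr(f\otimes f^v,\C{C}_c)$.
We call $J_c$ {\em good} if it is stable, $c$ is dense, and $f^v$ has at some place $u$ a factor $f_u$ of the following kind: $f_u$ is the projection of the unit of a Hecke algebra onto a supercuspidal Bernstein component.
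\end{Emp}

\begin{Prop}\label{P:good}
If $f\in C_c^\infty(G(F)/\Xi)$ has a non-zero stable orbital integral at an elliptic element, then $J(f)\ne0$ for some good $J$.
\end{Prop}

\begin{proof}
{\bf Step 1.} Choose distinct places $w,u,x_1,x_2$ other than $v$. Let $f_u\ne0$ be as in \ref{E:glob}(d). Put $f_{x_1}=\sum_s(-1)^{\dim s}\vol(G_s)^{-1}1_{G_s}$, where $s$ runs over the faces of an alcove.
Both functions are non-zero at $1$. By Proposition \ref{P:unit}, both have non-zero stable orbital integrals.

Consider the proper reductive subgroups of $H$ which contain a regular unipotent element. They fall into finitely many conjugacy classes. Each has smaller rank than $H$, because the centralizer of a regular unipotent element is unipotent.
So some non-zero invariant function on $H$ vanishes on all of them. Let $f_{x_2}$ be the spherical function with this Satake transform. It has a non-zero orbital integral at a split element.

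By weak approximation, there is a strongly regular $\gm_0\in G(K)$ which is elliptic at $w$, and at which the stable orbital integrals of $f,f_u,f_{x_1},f_{x_2}$ are non-zero. At each remaining place $x\ne w$, let $f_x$ be the characteristic function of
$G(\C{O}_x)\gm_0G(\C{O}_x)$. Finally, choose $f_w$ supported on the elliptic strongly regular set, with orbital integrals constant on stable classes and non-zero at $\gm_0$. Shrinking its support, we arrange that no stable class in $G(K)$ other than that of $\gm_0$
meets the supports at all places. Let $S$ consist of the named places and of those where $f_x$ is not the unit.

{\bf Step 2.} Let $f'$ be any test function with components $f_u$ and $f_w$. The simple trace formula of Deligne and Kazhdan \cite[\S4]{He} expresses $\Tr(f',\C{C})$ as a sum of orbital integrals at strongly regular elements $\gm$ which are elliptic at $w$.
Let $T$ be the centralizer of such a $\gm$. The group $G_{sc}$ has trivial $H^1$ over $K$ and over each $K_x$. So the classes in the stable class of $\gm$ are indexed, globally and locally, by the image of $H^1(\cdot,T_{sc})$ in $H^1(\cdot,T)$.
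Since $T_{sc}$ is anisotropic at $w$, Tate--Nakayama duality shows that
\[
H^1(K,T_{sc})\to\bigoplus_{x\ne w}H^1(K_x,T_{sc})
\]
is surjective. Its kernel is finite. Hence the stable class of $\gm$ contributes a positive constant times $O_\gm(f_w)\prod_{x\ne w}SO_\gm(f'_x)$.

It follows that the trace is stable in the variable at $v$, and that it is non-zero for the function of Step 1. Varying the Hecke operators outside $S$, we see that each $J_c$ is stable. Moreover $J_c(f)\ne0$ for some $c$.

{\bf Step 3.} It remains to show that this $c$ is dense. Let $\Pi$ contribute to $J_c$, and let $\sigma$ be a parameter of $\Pi$. Since $\Tr\Pi_{x_1}(f_{x_1})\neq0$, the representation $\Pi_{x_1}$ has the cuspidal support of a character.
So the real part of $\sigma$ at $x_1$ is the half sum $\rho$ of the positive coroots of $H$. The monodromy at $x_1$ is a sum of simple root vectors, indexed by a set $I$.

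By \cite{LaL}, the irreducible constituents of $V\circ\sigma$ are pure for all $V$. Their weights define a real cocharacter $\la$, which is the real part of $\sigma$ at every unramified place. By \cite[1.8.4]{De2} we have $\rho=\la+\rho_I$.
Suppose that $I$ omits a simple root, and let $\eta$ be a positive multiple of the corresponding fundamental weight. Then $\lan\eta,\la\ran=\lan\eta,\rho\ran$. By Casselman's asymptotics, for $x\notin S$ the matrix coefficients of $\Pi_x$ do not all
tend to zero along the cocharacter $\eta$. By the Howe--Moore theorem, a simple factor of $G_{sc}(K_x)$ acts trivially on $\Pi_x$. By strong approximation the same factor acts trivially on the supercuspidal representation $\Pi_u$, which is impossible.

So the monodromy at $x_1$ is regular. Our choice of $f_{x_2}$ now shows that the reductive group $\ov{\sigma(\Gamma)}$ equals $H$.
\end{proof}

\subsection{Temperedness}

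Let $c$ be dense with parameter $\sigma$, and let $\Pi\subset\C{C}_c$ be irreducible. By \cite{LaL} and \cite[1.8.4]{De2}, the restriction $\sigma_v$ is pure of weight zero. Hence $\vp_{\Pi_v}$ is of tempered type, and its pure extension $\psi$
is the Frobenius semisimplification of $\sigma_v$.

\begin{Prop}\label{P:surv}
Let $X$ be a complex of $G(F)$-representations with cohomology of finite total length. If some map $X\to\Pi_v[-n]$ is non-zero on $H^n$, then $i_!X$ is not $\psi$-negligible.
\end{Prop}

\begin{proof}
We may assume that $n=0$. The embedding of $\Pi_v$ into $i^*\C{I}$ gives a map $i_!X\to\C{I}$. Suppose that $a_{i_!X}=0$ and $a(\psi)\ne0$. Then $H^0(i^*a_{\C{I}})$ kills a non-zero vector of $\Pi$. Also $a(\sigma_v)\ne0$, because $\psi$ lies in the closure of the orbit of $\sigma_v$.

We may take $a$ to be given by an equivariant map $H^m\to V$, evaluated on $m$ elements of $W_F$. By the construction of the spectral action, $a_{\C{I}}$ is the composite of a creation map, the action of these elements, and a map coming from $\Rep H$.
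Since $\sigma$ is dense, some tuple $(\sigma(\gm_1),\dots,\sigma(\gm_k))$ has a closed orbit and trivial stabilizer. So there is an equivariant map $a':H^k\to V^*$ whose value at this tuple pairs non-trivially with $a(\sigma_v)$.

By \ref{E:glob}(c), $a'$ defines in the same way a map $H^0(i^*T_V\C{I})\to H^0(i^*\C{I})$. Its composite with $H^0(i^*a_{\C{I}})$ is a global excursion operator. The only eigenvalue of this operator on $\C{C}_c$ is $\lan a'(\sigma),a(\sigma_v)\ran\ne0$.
So it kills no non-zero vector of $\Pi$, a contradiction.
\end{proof}

\begin{Cor}\label{C:temp}
We have $\epsilon=1$, and $\Pi_v$ is tempered. In particular, every good $J$ is tempered.
\end{Cor}

\begin{proof}
Apply Proposition \ref{P:good} to $SL_2$ and to the Euler--Poincar\'e function of the Steinberg representation. We get $\Pi$ as above whose component $\Pi_v$ is Steinberg or trivial. By strong approximation it is Steinberg, so it is a quotient of $i_B(\delta_B^{-1/2})$.
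If $\epsilon=-1$, this contradicts Propositions \ref{P:neg}(a) and \ref{P:surv}. So $\epsilon=1$.

In general, a non-tempered $\Pi_v$ is a quotient of a standard module with a strictly dominant exponent $\la$ on a proper Levi subgroup. Taking $\om=\la$, we get the same contradiction.
\end{proof}

\subsection{Discreteness}

\begin{Prop}\label{P:disc}
Let $\pi$ be an irreducible representation of $G(F)/\Xi$. If $J_c(f_\pi)\ne0$ for a good $J_c$, then $\vp_\pi$ is of discrete type.
\end{Prop}

\begin{proof}
Assume that $\vp=\vp_\pi$ is not of discrete type. Put $r=\rk H$. Choose a level $U$, hyperspecial outside $S$ and pro-$p$ at some place, under which $f_\pi\otimes f^v$ is bi-invariant.

{\bf Step 1: choice of $\ell$.} By \ref{E:par}(a) we may change $\ell$. The parameters attached to $c$ form a compatible system with dense image. By theorems of Chin and Larsen (see \cite[Prop. 6.6]{BHKT}), there are arbitrarily large $\ell$
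for which the image of the reduction $\ov\sigma$ lies in $H(\B{F}_\ell)$ and contains the image of $H_{sc}(\B{F}_\ell)$. Take $\ell$ so large that $f_u$ is integral, the order of the Weyl group $W$ is a unit, and $c$ is not congruent to any other eigensystem of level $U$.
Let $\C{O}\subset\La$ be a sufficiently large ring of integers, finite over $\B{Z}_\ell$.

For $x\in S$, let $R_x$ be the ring of all $H$-valued lifts of $\ov\sigma|_{K_x}$. It is a completed local ring of the scheme of cocycles. This scheme is flat over $\C{O}$ and equidimensional of relative dimension $\dim H$ \cite{DHKM}.

In its generic fiber, consider the points with semisimplification $\vp$. They form finitely many loci, one for each class of extensions $(\vp,N')$. Allowing for the unipotent part of Frobenius, such a locus has dimension $\dim H-\rk Z_H(\vp,N')$.
By \ref{E:par}(c) this is less than $\dim H$. So there is an integral invariant function $y$ on the cocycles which vanishes at $\vp$ but on no irreducible component of $R_v[1/\ell]$.

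{\bf Step 2: auxiliary places.} Let $m$ be the dimension of $H^1(\Gamma_S,\operatorname{ad}\ov\sigma(1))$, where $\Gamma_S$ is the Galois group with ramification in $S$. For each $n$ there is a set $Q_n$ of $m$ places outside $S$ with the following properties. For $x\in Q_n$
we have $q_x\equiv1\bmod\ell^n$, and $\ov\sigma(\Fr_x)$ is strongly regular with eigenvalues in the residue field of $\C{O}$. No non-zero class in the group above is trivial at all places of $Q_n$. This is the Chebotarev argument of \cite[Prop. 5.19]{BHKT}, which uses only
the image of $\ov\sigma$.

Consider deformations unramified outside $S\cup Q_n$ and framed at $S$. Each place of $Q_n$ contributes $r$ to the Greenberg--Wiles formula. So their deformation ring is a quotient of
\[
R_\infty=\Big(\wh{\bigotimes}_{x\in S}R_x\Big)[[y_1,\dots,y_{mr}]],\qquad\dim R_\infty=1+|S|\dim H+mr .
\]

{\bf Step 3: the modules.} For $x\in Q_n$, the Iwahori subgroup maps onto a quotient $\Delta_x\cong(\B{Z}/\ell^n)^r$ of the adjoint torus over the residue field. Define $U_n$ by replacing $U_x$ with the kernel, and put $\Delta_n=\prod_x\Delta_x$.
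The stabilizers in $G(K)\Xi$ are $p$-groups, so $C_c(G(K)\Xi\backslash G(\B{A})/U_n,\C{O})$ is free over $\C{O}[\Delta_n]$. The idempotent $f_u$ cuts out a direct summand of finite rank consisting of cusp forms.
Let $L_n$ be its localization at the maximal ideal of the excursion algebra given by $\ov\sigma$. It is again free over $\C{O}[\Delta_n]$. By \cite[\S13]{LaV} and \cite[Thm. 4.10]{BHKT}, the deformation ring acts on $L_n$ through excursion operators.
We need two further properties.

First, $\C{O}[\Delta_x]^W$ acts through the deformation ring. Indeed, the representations occurring at $x$ lie in the principal series, so this algebra acts through the Bernstein center. By compatibility with induction and \ref{E:glob}(c), it acts by invariant functions of
a tame inertia element at $x$.

Second, the trace of $f_\pi\otimes f^v$ on the coinvariants $(L_n)_{\Delta_n}\otimes\La$ is $|W|^mJ_c(f_\pi)$. Indeed, let $\Pi$ contribute. For $x\in Q_n$, the representation $\Pi_x$ has Iwahori fixed vectors. Its Satake parameter is strongly regular modulo $\ell$, while $q_x\equiv1$.
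So $\Pi_x$ is an irreducible unramified principal series, with $|W|$ independent Iwahori fixed vectors. Thus $\Pi$ has level $U$, and by Step 1 it lies in $\C{C}_c$.

{\bf Step 4: patching.} Add the framing variables and patch the $L_n$ along an ultrafilter, as in the Taylor--Wiles method. We get a finite free module $L_\infty$ over a power series ring $S_\infty$ over $\C{O}$, with $\dim S_\infty=\dim R_\infty$.
It carries commuting $S_\infty$-linear actions of $R_\infty$ and of the Hecke algebras at the places of $S\smallsetminus u$. By the first property, the subring $S'=S_\infty^{W^m}$ acts through $R_\infty$. By the second, the trace
$\Tr_{S_\infty}(f_\pi\otimes f^v,L_\infty\otimes\La)$ specializes to $|W|^mJ_c(f_\pi)$ under the augmentation.

The image of $R_\infty$ in $\End L_\infty$ is finite and torsion free over $S'$. So its minimal primes have characteristic zero and dimension $\dim R_\infty$, and $y$ lies in none of them. Hence $y$ is invertible on the generic fiber of $L_\infty$ over $S_\infty$.
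By \ref{E:glob}(c), $y$ acts through the Bernstein center at $v$. So no irreducible constituent of the generic fiber has the cuspidal support of $\pi$ at $v$. The function $f_\pi$ has trace zero on all other irreducible representations, over any extension of $\La$.
Thus the trace above vanishes, and $J_c(f_\pi)=0$.
\end{proof}

\section{Discrete packets}

In this section all irreducible representations of $G(F)$ are trivial on $\Xi$.

\subsection{A quotient of the category of sheaves}

\begin{Lem}\label{L:types}
Let $\pi$ be irreducible and tempered.

(a) If $\pi$ is a discrete series, then $\pi^{st}\ne0$, the parameter $\vp_\pi$ is of discrete type, and $\pi\cong\Pi_v$ for some $\Pi\subset\C{C}_c$ with $c$ dense.

(b) Otherwise $\vp_\pi$ is not of discrete type, and $\pi^{st}=0$.
\end{Lem}

\begin{proof}
(a) Since $f_\pi(1)=d(\pi)\neq0$, Proposition \ref{P:unit} shows that $\pi^{st}\ne0$. By Proposition \ref{P:good}, $J_c(f_\pi)\ne0$ for a good $J_c$. So $\vp_\pi$ is of discrete type by Proposition \ref{P:disc}.
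Also $\lan\pi,\Pi_v\ran\ne0$ for some $\Pi\subset\C{C}_c$. Since $\Pi_v$ is tempered, it is isomorphic to $\pi$.

(b) The representation $\pi$ is a summand of one induced from a discrete series of a proper Levi subgroup $M$. By (a) for $M$, the pure extension of $\vp_\pi$ factors through $\wh{M}$. So $\vp_\pi$ is not of discrete type.
Now $\pi^{st}=0$ by Propositions \ref{P:good} and \ref{P:disc}.
\end{proof}

\begin{Emp}\label{E:cat}{\bf Notation.}
(a) Fix the parameter $\vp$ of a discrete series, with pure extension $\psi$. Let $\C{F}$ be the category of finite objects with parameter $\vp$ on the component of $\Bun_G$ containing the trivial bundle. Let $\C{K}\subset\C{F}$ consist of the $\psi$-negligible objects.

(b) For a discrete series $\pi$ with parameter $\vp$, let $\C{D}_\pi$ be the triangulated subcategory generated by $i_!\pi$. These subcategories are mutually orthogonal. Let $\C{D}$ be their direct sum.

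(c) For non-basic $b$, fix a strictly $P_b$-dominant $\om_b$. A finite length complex $X$ of $G_b(F)$-representations splits as $X^+\oplus X^-$, where the real parts $\la$ of the central characters satisfy $(\la,\om_b)\ge0$ on $X^+$ and $(\la,\om_b)<0$ on $X^-$.

Let $\C{N}_!\subset\C{F}$ be generated by the objects $i_{b!}X^+$ with parameter $\vp$. Let $\C{N}_\sharp\subset\C{F}$ be generated by the objects $i_{b\sharp}X^-$ and $i_!E$ with parameter $\vp$, where $E$ is a non-tempered standard module of $G(F)$.
\end{Emp}

\begin{Prop}\label{P:quot}
The functor $\C{D}\to\C{F}/\C{K}$ is an equivalence. For $X\in\C{F}$, the class of $i^*X$ in $\ov{R}$ equals the class of the corresponding object of $\C{D}$.
\end{Prop}

\begin{proof}
There are no non-zero maps from $\C{N}_\sharp$ to $\C{D}$ or $\C{N}_!$, and none from $\C{D}$ to $\C{N}_!$. This follows from the adjunctions, from the disjointness of the central characters of $X^+$ and $X^-$, and from the vanishing of $\Ext^*(E,\pi)$ for tempered $\pi$.
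The last vanishing is second adjointness combined with Casselman's criterion.

The three categories generate $\C{F}$. To see this, let $X\in\C{F}$ be supported on a finite open set, and let $b\neq1$ be a closed point of this set. Taking the cone of $i_{b\sharp}(i_b^*X)^-\to X$, and then the fiber of the map to $i_{b!}(i_b^*X)^+$, removes $b$ from the support.
So we reduce to the trivial stratum. There we use the Langlands classification, together with the fact that tempered representations with parameter $\vp$ are discrete series (Lemma \ref{L:types}).

We thus have a semiorthogonal decomposition of $\C{F}$, and the quotient by $\C{N}_!$ and $\C{N}_\sharp$ is $\C{D}$. Both categories lie in $\C{K}$, by Proposition \ref{P:neg} applied with $\om=\om_b$, with $\om=-\om_b$, and with the exponent of $E$.
A non-zero object of $\C{D}$ admits a map to a shift of a discrete series which is non-zero on cohomology. By Lemma \ref{L:types}(a) and Proposition \ref{P:surv}, it is not in $\C{K}$. This proves the first assertion.

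For the second, only the objects $i_{b\sharp}X$ with $X$ irreducible need an argument. Let $N$ be the unipotent radical of $P_b$. Twist $X$ by the characters $\chi_s=s^{\operatorname{val}\det(\cdot,\Lie N)}$, where $s\in\La^\times$.
By \ref{E:bun}(c), the complexes $i^*i_{b\sharp}(X\chi_s)$ form an admissible family over $\La[s^{\pm1}]$. So the trace of $f_{\pi'}$ on them is a regular function of $s$, for every irreducible $\pi'$. It vanishes for all but finitely many $s$, because the parameter varies with $s$.
Hence it vanishes at $s=1$, and the class of $i^*i_{b\sharp}X$ in $\ov{R}$ is zero.
\end{proof}

\subsection{Positivity}

For discrete series $\pi,\pi'$ put $s(\pi,\pi')=\lan\pi',\pi^{st}\ran$. By Corollary \ref{C:avg} and Lemma \ref{L:types}, $\pi^{st}=\sum_{\pi'}s(\pi,\pi')\pi'$. This is a finite sum over discrete series with the same parameter as $\pi$.
The matrix $s$ is real, symmetric and idempotent.

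\begin{Prop}\label{P:pos}
There are signs $e(\pi)$ such that $e(\pi)e(\pi')s(\pi,\pi')\ge0$ for all $\pi,\pi'$.
\end{Prop}

\begin{proof}
By Proposition \ref{P:quot}, the operators $T_V$ with $V\in\Rep H$ act on $\C{D}$. We write $\pi$ for $i_!\pi$.

We first show that, for fixed $\pi$, the cohomological degrees of $T_V\pi\in\C{D}$ are bounded independently of $V$. By \ref{E:neg}, the functor $K\mapsto K\ast\pi$ from $\Perf(\Par_H)$ to $\C{F}/\C{K}$ kills the complexes which are acyclic at $\psi$.
The quotient of $\Perf(\Par_H)$ by these complexes is a full subcategory of $\Perf(BS_\psi)$, by \ref{E:par}(c) and the localization theorem \cite{Ne}. Choose $V_1$ containing every irreducible representation of the finite group $S_\psi$.
In the quotient, every $V$ is a direct summand of a multiple of $V_1$. So $T_V\pi$ is a direct summand of a multiple of $T_{V_1}\pi$, and the claim follows.

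Suppose that the $\C{D}_{\pi'}$-component of $T_V\pi$ is non-zero. Let $t_V(\pi,\pi')$ and $b_V(\pi,\pi')$ be its top and bottom degrees. By d\'evissage, the corresponding functor $\C{D}_\pi\to\C{D}_{\pi'}$ adds exactly these numbers to the top and bottom degrees
of every non-zero object.

Write $\pi\sim\pi'$ if such a $V$ exists. This relation is transitive by the preceding remark and symmetric by adjunction. Suppose that $V$ relates $\pi$ to $\pi'$ and $V'$ relates $\pi'$ to $\pi$. Boundedness for the powers of $V\otimes V'$ gives
\[
t_V(\pi,\pi')+t_{V'}(\pi',\pi)\le0\le b_V(\pi,\pi')+b_{V'}(\pi',\pi).
\]
Hence $t_V(\pi,\pi')=b_V(\pi,\pi')$, and this number is independent of $V$. It is additive along chains, so it equals $n(\pi')-n(\pi)$ for some integer valued function $n$.

Put $e(\pi)=(-1)^{n(\pi)}$. By the second assertion of Proposition \ref{P:quot}, we have $e(\pi)e(\pi')\lan\pi',i^*T_Vi_!\pi\ran\geq0$ for all $V$. Now apply Corollary \ref{C:avg}.
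\end{proof}

\begin{Thm}\label{T:pack}
The discrete series has a partition into finite packets $\Sigma$ such that $\Th\mapsto\Th^{st}$ is the orthogonal projection of $\ov{R}$ onto the span of the $\Th_\Sigma$. The members of a packet have the same parameter.
\end{Thm}

\begin{proof}
We have $s(\pi,\pi)=\lan\pi^{st},\pi^{st}\ran>0$. By Proposition \ref{P:pos} and idempotence, $s(\pi,\pi')\ne0$ is an equivalence relation. Its classes are finite, and we define them to be the packets.
On a packet, $s$ is conjugate to an idempotent matrix with positive entries, so it has rank one by Perron's theorem.

The function $f_\pi-f_{\pi^{st}}$ is unstable. So Proposition \ref{P:unit} gives $d(\pi)=\sum_{\pi'}s(\pi,\pi')d(\pi')$. Thus $\Th_\Sigma$ spans the image on $\Sigma$. The remaining tempered representations are killed by Lemma \ref{L:types}(b).
\end{proof}

Stable averaging commutes with twisting by unramified characters. So the partition extends, by unitary unramified twists, to all discrete series of $G(F)$.

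\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{T:A}}

\begin{Lem}\label{L:proj}
Let $J$ be a stable, tempered, locally finite sum. Then $A(J)$ is a locally finite combination $\sum a_\Sigma\Th_\Sigma$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:jac} with $P=G$ and twisting, we may assume that $J$ is trivial on $\Xi$. For $\Th\in\ov{R}$ the function $f_\Th-f_{\Th^{st}}$ is unstable, so $\lan\Th,J\ran=\lan\Th^{st},J\ran$.
Put $a_\Sigma=\lan\Th_\Sigma,J\ran/\lan\Th_\Sigma,\Th_\Sigma\ran$. By Theorem \ref{T:pack}, $J-\sum a_\Sigma\Th_\Sigma$ is orthogonal to $\ov{R}$. In each Bernstein component it is therefore a combination of properly induced tempered representations, and $A$ kills it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
(a) The second assertion is Lemma \ref{L:proj}. For the first, it suffices to treat packets trivial on $\Xi$. Let $f$ be unstable. Only finitely many of the numbers $\Th_\Sigma(f)$ are non-zero. So there is a combination $\Th$ of the $\Th_\Sigma$ with
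$\lan\Th,\Th_\Sigma\ran=\Th_\Sigma(f)$ for all $\Sigma$.

Let $J$ be good. It is stable and tempered, so $A(J)=\sum a_\Sigma\Th_\Sigma$ is stable by \ref{E:A}. Hence
\[
J(f_\Th)=\lan\Th,A(J)\ran=\sum a_\Sigma\Th_\Sigma(f)=A(J)(f)=0 .
\]
By Proposition \ref{P:good} we get $\Th^{st}=0$. Since $\Th=\Th^{st}$, all the numbers $\Th_\Sigma(f)$ vanish.

(b) One direction follows from (a) and Lemma \ref{L:jac}. Conversely, let $f$ be killed by all the $i_M(\Th_\Sigma)$. Its constant terms have the same property. By induction on the rank they are unstable, so the non-elliptic stable orbital integrals of $f$ vanish.

Let $J$ be stable and tempered, and write $J=A(J)-\sum c_Mi_Mr_M^w(J)$. The first term kills $f$ by Lemma \ref{L:proj}. The others kill $f$ because $r_M^w(J)$ is stable and the constant terms of $f$ are unstable. So $J(f)=0$.

Our hypothesis on $f$ is preserved by unitary unramified twists. We may therefore assume that every unramified character is constant on the support of $f$. Then $f$ and its pushforward to $G(F)/\Xi$ have the same stable orbital integrals on the corresponding coset.
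Every good $J$ kills the pushforward. By Proposition \ref{P:good}, the elliptic stable orbital integrals of $f$ vanish too.
\end{proof}

\subsection{Proof of Theorem \ref{T:B}}

\begin{proof}[Proof of Theorem \ref{T:B}]
Theorem \ref{T:A}(b) shows that (iii) implies (ii). Proposition \ref{P:unit} shows that (ii) implies (i).

The elements satisfying (iii) form a unital subalgebra $Z'\subset Z_G$. It contains the image of $Z_G^{spec}$, by Theorem \ref{T:pack}. Viewed as an algebra of functions on the tempered dual, it is closed under complex conjugation. It remains to show that $Z_G^{st}\subset Z'$.

Let $z\in Z_G^{st}$ and let $f$ be unstable. For a discrete series $\pi$ of $M$, write $z(\pi)$ for the scalar by which $z$ acts on $i_M(\pi)$. For $z'\in Z'$ the function $z'f$ is unstable. So the Plancherel formula \cite{Wa} gives
\[
0=(zz'f)(1)=\sum_Mc'_M\int z'(\pi)z(\pi)\mu(\pi)d(\pi)\Tr i_M(\pi)(f)\,d\pi .
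\]
Here $M$ runs over the conjugacy classes of Levi subgroups, $c'_M>0$, and $\mu$ is Harish-Chandra's function. The integral is over the discrete series of $M$, with the measure coming from unitary unramified twists. Only finitely many compact orbits contribute.

By the Stone--Weierstrass theorem, we may replace $z'$ by any continuous function of the parameter of $i_M(\pi)$. By Lemma \ref{L:types}, $\vp_\pi$ is of discrete type for $M$. So $Z(\wh{M})^0$ is a maximal torus in the centralizer in $\wh{G}$ of its pure extension.
Hence the parameter of $i_M(\pi)$ determines the pair $(M,\vp_\pi)$ up to conjugacy. The integrand is invariant under the relative Weyl group $W(M)$, and $\pi\mapsto\vp_\pi$ commutes with twisting. We conclude that
\[
J_\phi:=\sum_{\vp_\pi=\phi}z(\pi)\mu(\pi)d(\pi)\,i_M(\pi)
\]
kills $f$ for almost every parameter $\phi$ of $M$. By continuity this holds for every $\phi$. So each $J_\phi$ is stable.

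By Lemma \ref{L:jac}, $r_M^w(J_\phi)$ is stable. By the geometric lemma it is a positive multiple of
\[
\sum_{\vp_\pi\in W(M)\phi}z(\pi)\mu(\pi)d(\pi)\,\pi .
\]
Lemma \ref{L:proj} now shows that $z\mu$ is constant on every packet of $M$. By Proposition \ref{P:unit} this applies to $z=1$, so $\mu$ is constant on packets. Since $\mu$ is non-zero on a dense set of twists of any packet, $z$ is constant on packets. Thus $z\in Z'$.
\end{proof}

\begin{Cor}\label{C:zero}
The stable elements of the depth zero center $Z_G^0=z^0Z_G$ form a subalgebra with unit $z^0$.
\end{Cor}

\begin{proof}
By \cite{BKV2}, $\nu_{z^0}$ is a multiple of the restriction of the Steinberg character to $\bigcup_xG_{x,0+}$. The characteristic function of this open and closed set is stable, as in the proof of Proposition \ref{P:unit}. The Steinberg character is stable by
Corollary \ref{C:sing}. So $z^0\in Z_G^{st}$, and the assertion follows from Theorem \ref{T:B}.
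\end{proof}

\end{document}
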